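\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage[utf8]{inputenc}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ehr}{\operatorname{Ehr}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newenvironment{proof}{\begin{trivlist}\item{\bf{Proof.}}}
  {\hfill\rule{2mm}{2mm}\end{trivlist}}

\title{Scissors congruence, Ehrhart polynomials\\ and their $q$-analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

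\begin{document}

\maketitle

\begin{abstract}
  We prove that, in every dimension, two lattice polytopes with the
  same Ehrhart polynomial can be cut into finitely many rational
  simplices that match under unimodular maps. This answers a question
  of Haase and McAllister. We also decide when one lattice polytope
  can be packed into another in this way, and we show that Chapoton's
  $q$-Ehrhart series is the complete stable invariant of the
  corresponding weighted problem.
\end{abstract}

\section*{Introduction}

A lattice polytope $P$ in $\RR^n$ has an Ehrhart polynomial $L_P$,
whose value at a positive integer $m$ counts the lattice points of
$mP$ \cite{ehrhart}. Chapoton \cite{chapoton} refined this count by
giving each lattice point $x$ the weight $q^{\lambda(x)}$, for a linear
form $\lambda$. He showed that the main features of the classical
theory survive. This article determines what these invariants measure.

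There is an evident way to change $P$ without changing $L_P$. Cut it
into finitely many relatively open rational simplices, and move each
of them by an element of $\GL_n(\ZZ)\ltimes\ZZ^n$ so that they remain
disjoint. Two sets related in this way are called equidecomposable.
Haase and McAllister \cite{haase_mcallister} asked whether lattice
polytopes with the same Ehrhart polynomial are always
equidecomposable. This is a lattice form of Hilbert's third problem.
The answer is positive for polygons by Greenberg \cite{greenberg}, and
in dimension $3$ by Erbe, Haase and Santos \cite{ehs}. As far as we
know, the question was open in every dimension $n\geq 4$.

Our main result, theorem \ref{main}, gives a positive answer in all
dimensions. Every equality between Ehrhart polynomials of lattice
polytopes therefore comes from a single piecewise linear bijection,
which works for all dilations at once. The theorem also treats
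inclusions. The pieces of $P$ can be made to fit inside $Q$ if and only
if, for every $d$, the polytope $P$ has no more points of denominator
$d$ than $Q$.

It follows that the $h^*$-vector of every lattice polytope counts
half-open unimodular simplices into which the polytope can be
rearranged. No unimodular triangulation is needed for this.

We then require the maps to preserve a linear form $\lambda$. The
$q$-Ehrhart series turns out to be the complete stable invariant: two
rational polytopes have the same series exactly when they become
equidecomposable after adding the same pieces to both. Here the added
pieces may have larger dimension. The literal $q$-analogue of the main
theorem is false, already in the plane. It does hold for order
polytopes of posets, the main special case studied in \cite{chapoton}.

\medskip

The starting point of the proof is a theorem of Betke and Kneser
\cite{betke_kneser}, which gives equidecomposability after adding a
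common set. The difficulty is to cancel this set. For Euclidean
motions, cancellation is a theorem of Zylev \cite{zylev,sah}, and we
follow the outline of his argument. It rests on the fact that a set of
small volume fits into a set of large volume. This fails for unimodular
maps, since they preserve denominators. The main new step is a
substitute for it, proposition \ref{packing}, obtained from the
equidistribution of orbits of transvections. Its proof uses a greedy
matching of a kind familiar in topological dynamics, see
\cite{naryshkin}.

For rational polygons, Turner and Wu \cite{turner_wu} have shown that
the Ehrhart function is not a complete invariant. Other work on the
$q$-analogue includes \cite{kim_song,beck_kunze}. A different
$q$-analogue, which is not considered here, was introduced in
\cite{reiner_rhoades}.

\medskip

Section \ref{cutting} sets up the notation and recalls the theorem of
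Betke and Kneser. Section \ref{cancel} contains the packing and
cancellation results. In section \ref{lattice}, they are applied to
lattice polytopes. Section \ref{weighted} is about $q$-Ehrhart series,
and section \ref{posets} about order polytopes.

\section{Cutting and pasting}
\label{cutting}

This section introduces the equivalence relation and describes its
stable version for lattice polytopes. The material is classical.

\medskip

Fix $n\geq 1$. Let $\Gamma$ be the group of maps $x\mapsto gx+z$ on
$\RR^n$, with $g\in\GL_n(\ZZ)$ and $z\in\ZZ^n$.

A \textbf{cell} is the relative interior of a simplex with rational
vertices. A \textbf{polyhedral set} is a finite union of cells, and is
in particular bounded. Any finite family of polyhedral sets has a
common decomposition into disjoint cells. Polyhedral sets are stable
under union, intersection and difference, and under intersection with
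rational half-spaces.

A map between polyhedral sets is \textbf{piecewise unimodular} if its
domain has a finite partition into polyhedral sets, on each of which
the map agrees with an element of $\Gamma$. We write $A\preceq B$ if
there is such an injection from $A$ to $B$. We write $A\sim B$, and say
that $A$ and $B$ are \textbf{equidecomposable}, if there is such a
bijection. Both relations are transitive.

The denominator of $x\in\QQ^n$ is the least $d\geq1$ such that
$dx\in\ZZ^n$. Let $N_d(A)$ be the number of points of denominator $d$
in $A$. The Ehrhart function of $A$ is
\begin{equation}
  \label{LN}
  L_A(m)=\#(mA\cap\ZZ^n)=\sum_{d\mid m}N_d(A)\qquad(m\geq1).
\end{equation}
By M\"obius inversion, it carries the same information as the numbers
$N_d(A)$. The group $\Gamma$ preserves denominators and volume. Hence
$A\preceq B$ implies $N_d(A)\leq N_d(B)$ for all $d$.

Let $A\sqcup B$ denote the union of $A$ with an integer translate of
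$B$ that is disjoint from $A$. Under this operation, polyhedral sets
up to $\sim$ form a commutative monoid. Let $[A]$ be the class of $A$
in its Grothendieck group. Thus
\begin{equation}
  \label{stable}
  [A]=[B]\quad\Longleftrightarrow\quad
  A\sqcup X\sim B\sqcup X\ \text{ for some polyhedral set }X.
\end{equation}
Passing to a common decomposition shows that every integer linear
relation between indicator functions of polyhedral sets also holds
between their classes.

A \textbf{lattice set} is a finite disjoint union of cells with
vertices in $\ZZ^n$. Every lattice polytope is a lattice set, as it can
be triangulated without new vertices.

Let $S$ be a cell with vertices $v_0,\dots,v_k$ in $\ZZ^n$. Its
normalised volume $\nu(S)$ is the index of the group generated by the
vectors $(1,v_i)$ in the group of lattice points of their linear span.
The cell is unimodular if $\nu(S)=1$. The unimodular cells of dimension
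$k$ form a single orbit under $\Gamma$. Let $\Delta_k$ be one of them.
Its Ehrhart function is $\binom{m-1}{k}$.

The next statement is due to Betke and Kneser \cite{betke_kneser}. We
include the short proof.

\begin{proposition}
  \label{bk}
  For every lattice set $A$, there are integers $c_0,\dots,c_n$ such that
  \begin{equation}
    [A]=\sum_k c_k[\Delta_k]
    \qquad\text{and}\qquad
    L_A(m)=\sum_k c_k\binom{m-1}{k}.
  \end{equation}
  In particular, $L_A$ determines $[A]$.
\end{proposition}

\begin{proof}
  The second formula follows from the first, and it determines the
  $c_k$. It is enough to prove the first formula for a cell $S$ with
  vertices $v_0,\dots,v_k$ in $\ZZ^n$. We use induction on $k$, and
  then on $\nu(S)$.

  Suppose that $\nu(S)>1$. There is then a nonzero lattice vector
  $\sum\alpha_i(1,v_i)$ with $0\leq\alpha_i<1$. The sum
  $h=\sum\alpha_i$ is a positive integer, smaller than the number of
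  nonzero $\alpha_i$. Subtract $1$ from $h-1$ of the nonzero
  coefficients. This gives a lattice point $z=\sum\beta_iv_i$ with
  $\sum\beta_i=1$ and $|\beta_i|<1$ for all $i$.

  For $\beta_i\neq0$, let $S_i$ be the cell obtained by replacing $v_i$
  with $z$. Then $\nu(S_i)=|\beta_i|\nu(S)<\nu(S)$. The convex hull of
  $z,v_0,\dots,v_k$ has a triangulation whose maximal cells are the
  $S_i$ with $\beta_i>0$. It has another one whose maximal cells are
  $S$ and the $S_i$ with $\beta_i<0$. Comparing them expresses $[S]$
  through the $[S_i]$ and classes of lattice cells of smaller dimension.
\end{proof}

\subsection{Examples}

\begin{example}
  The unit square and the triangle with vertices $(0,0)$, $(2,0)$,
  $(0,1)$ both have Ehrhart polynomial $(m+1)^2$. They share the
  triangle with vertices $(0,0),(1,0),(0,1)$. The map
  $(x,y)\mapsto(x,1-x+y)$ does not fix this triangle, but the map
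  $(x,y)\mapsto(1-y,\,x+2y-1)$ fixes its hypotenuse pointwise and sends
  $(2,0)$ to $(1,1)$. The latter map therefore carries the rest of the
  large triangle onto the rest of the square.
\end{example}

\begin{example}
  \label{segments}
  The rational segments $[1/5,6/5]$ and $[2/5,7/5]$ have the same
  Ehrhart function. They are not equidecomposable in $\RR^1$. The first
  meets the orbit $\pm1/5+\ZZ$ in three points, and the second in two.
\end{example}

\section{Cancellation}
\label{cancel}

The aim of this section is to remove the set $X$ from \eqref{stable}.
We assume throughout that $n\geq2$.

\medskip

A polyhedral set $A$ is \textbf{solid} at a point $y$ if $A$ contains
an $n$-dimensional cell whose closure contains $y$. The point $y$ need
not belong to $A$. If $A$ is solid at $y$ and is partitioned into
finitely many polyhedral sets, then one of the parts is solid at $y$.

\begin{definition}
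  A polyhedral set is \textbf{rich} if, for every $d\geq1$, it is solid
  at some point of denominator $d$.
\end{definition}

By the previous observation, if $A$ is rich and $A\preceq B$, then $B$
is rich.

\begin{lemma}
  \label{rich}
  \begin{enumerate}
  \item[(a)] A polyhedral set of positive volume is solid at some point
    of denominator $d$, for every sufficiently large $d$.
  \item[(b)] A rich set has rich subsets of arbitrarily small volume.
  \item[(c)] Every lattice set of dimension $n$ is rich.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Consider an open cube of side $\varepsilon$. By inclusion-exclusion,
  an interval of length $\varepsilon d$ contains at least
  $\varepsilon\varphi(d)-2^{\omega(d)}$ integers prime to $d$. Here
  $\varphi$ is Euler's function and $\omega(d)$ is the number of prime
  factors of $d$. This bound is positive for large $d$. The cube then
  contains a point of $\frac1d\ZZ^n$ whose first coordinate has
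  denominator $d$. This proves (a).

  For (b), take a small cube in the set. Then add one small
  $n$-dimensional cell for each of the finitely many denominators that
  the cube misses.

  For (c), take an $n$-dimensional lattice cell, a vertex $v$, and the
  primitive vector $w$ along an edge at $v$. The point $v+w/d$ has
  denominator $d$ and lies in the closure of the cell.
\end{proof}

\subsection{Neighbourhoods of rational points}

\begin{lemma}
  \label{transitive}
  The group $\Gamma$ is transitive on the points of denominator $d$.
\end{lemma}

\begin{proof}
  By an element of $\GL_n(\ZZ)$, move such a point to
  $(c/d,0,\dots,0)$, where $c$ is prime to $d$. Translate it to
  $\frac1d(c,d,0,\dots,0)$. The vector $(c,d,0,\dots,0)$ is primitive,
  so the point can now be moved to $(1/d,0,\dots,0)$.
\end{proof}

Let $\xi$ be an integer linear form and let $w$ be an integer vector
with $\xi(w)=0$. The transvection $v\mapsto v+\xi(v)w$ belongs to
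$\GL_n(\ZZ)$. Its $j$-th power is $v\mapsto v+j\xi(v)w$.

\begin{lemma}
  \label{contract}
  Let $C$ be a closed orthant, $K$ a nonempty open cone and $d\geq1$.
  There exists $g\in\GL_n(\ZZ)$, congruent to the identity modulo $d$,
  such that $g(C\setminus\{0\})\subset K$.
\end{lemma}

\begin{proof}
  Suppose that $\xi(w)=0$, $w\neq0$, and that $\xi$ is positive on
  $C'\setminus\{0\}$ for some closed cone $C'$. For large $j$, the map
  $v\mapsto v+jd\,\xi(v)w$ sends $C'\setminus\{0\}$ into any given open
  cone containing $w$. We use this twice.

  Choose $\xi_1$ positive on $C\setminus\{0\}$, and $w_1\neq0$ in its
  kernel. Choose $w_2\in K$ not parallel to $w_1$. Choose $\xi_2$ with
  $\xi_2(w_2)=0$ and $\xi_2(w_1)>0$. All these can be taken integral.
  The pair $(\xi_1,w_1)$ sends $C\setminus\{0\}$ into the half-space
  $\xi_2>0$. The pair $(\xi_2,w_2)$ then sends the image into $K$.
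\end{proof}

The next lemma says that, once the points themselves are removed, small
neighbourhoods of rational points take up arbitrarily little room.

\begin{lemma}
  \label{germs}
  Let $E$ be a finite set of rational points and let $V$ be a
  polyhedral set. Assume that, for each $x\in E$, the set $V$ is solid
  at a point $y_x$ with the same denominator as $x$. Then $E$ has an
  open polyhedral neighbourhood $O$ such that $O\setminus E\preceq V$.
\end{lemma}

\begin{proof}
  For each $x\in E$ and each closed orthant $C$, choose a nonempty open
  cone $K_{x,C}$ such that $V$ contains all points of $y_x+K_{x,C}$
  that are close to $y_x$. Since $n\geq2$, these finitely many cones
  can be chosen pairwise disjoint.

  Let $d$ be the denominator of $x$. By lemma \ref{transitive}, some
  element of $\Gamma$ sends $x$ to $y_x$. Moreover, if $g$ is congruent
  to the identity modulo $d$, then the map $x+v\mapsto x+gv$ belongs to
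  $\Gamma$. By lemma \ref{contract}, there is therefore
  $\gamma_{x,C}\in\Gamma$ that sends $x$ to $y_x$ and sends
  $x+(C\setminus\{0\})$ into $y_x+K_{x,C}$.

  Let $O$ be a union of small open cubes centred at the points of $E$.
  Partition each punctured cube into polyhedral sets, each contained in
  some $x+C$, and apply the maps $\gamma_{x,C}$. When the cubes are
  small enough, the images are disjoint and lie in $V$.
\end{proof}

\subsection{Packing}

\begin{proposition}
  \label{packing}
  Let $U$ and $V$ be polyhedral sets. Assume that $V$ is rich and that
  $\vol V>2n\vol U$. Then $U\setminus E\preceq V$ for some finite set
  $E$ of rational points.

  If moreover $N_d(U)\leq N_d(V)$ for all $d$, then $U\preceq V$.
\end{proposition}

The proof will use $n$ transvections. Each of them has well-distributed
orbits on the torus $\RR^n/\ZZ^n$, away from a family of parallel
hyperplanes. Where this is the case, a greedy matching succeeds. The
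$n$ families have only finitely many common points near $U$, and these
are handled by lemma \ref{germs}.

\begin{proof}
  By lemma \ref{rich}(b), there are disjoint polyhedral subsets
  $V_0,V_1,\dots,V_n$ of $V$ such that $V_0$ is rich and
  $\vol V_i>2\vol U$ for $1\leq i\leq n$.

  \smallskip\noindent\emph{Choice of the transvections.}
  Define $\ZZ^n$-periodic functions by
  \begin{equation*}
    u(x)=\#\bigl(U\cap(x+\ZZ^n)\bigr),\qquad
    v_i(x)=\#\bigl(V_i\cap(x+\ZZ^n)\bigr).
  \end{equation*}
  They are Riemann integrable on the torus, with integrals $\vol U$ and
  $\vol V_i$. Hence there are real trigonometric polynomials $f\geq u$
  and $g_i\leq v_i$ such that
  \begin{equation}
    \label{integrals}
    \int g_i>2\int f\qquad(1\leq i\leq n).
  \end{equation}
  Let $\mathcal K$ be the finite set of their nonzero frequencies. Its
  elements are integer linear forms.

  Choose linearly independent integer linear forms $\xi_1,\dots,\xi_n$,
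  none of them proportional to an element of $\mathcal K$. No element
  of $\mathcal K$ vanishes on the whole kernel of $\xi_i$. So there is
  an integer vector $w_i$ with $\xi_i(w_i)=0$ and $k(w_i)\neq0$ for all
  $k\in\mathcal K$. Put
  \begin{equation*}
    T_i(x)=x+\xi_i(x)w_i,
  \end{equation*}
  and let $b$ be a positive common multiple of all the integers $k(w_i)$.

  \smallskip\noindent\emph{The exceptional points.}
  Let $E$ be the set of points $x$ in the closure of $U$ such that
  $b\,\xi_i(x)\in\ZZ$ for every $i$. It is finite and consists of
  rational points. By lemma \ref{germs}, it has an open polyhedral
  neighbourhood $O$ with $O\setminus E\preceq V_0$.

  By compactness, there is a rational $\delta>0$ such that every point
  of $U\setminus O$ satisfies
  \begin{equation}
    \label{far}
    \dist(b\,\xi_i(x),\ZZ)\geq\delta
  \end{equation}
  for at least one index $i$. Partition $U\setminus O$ into polyhedral
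  sets $U_1,\dots,U_n$ such that \eqref{far} holds on $U_i$. It remains
  to prove that $U_i\preceq V_i$. Fix $i$, and write $T=T_i$.

  \smallskip\noindent\emph{Equidistribution.}
  For $x\in U_i$ and $k\in\mathcal K$, we have
  \begin{equation*}
    k(T^jx)=k(x)+j\theta,\qquad\text{where }\theta=k(w_i)\,\xi_i(x).
  \end{equation*}
  By \eqref{far}, $\dist(\theta,\ZZ)\geq\delta/b$. The sums of
  $\exp(2\pi\sqrt{-1}\,k(T^jx))$ over intervals of integers $j$ are
  geometric. They are therefore bounded independently of $x$ and of the
  interval. So there is a constant $M$ such that, for all $x\in U_i$
  and all $N\geq1$,
  \begin{equation*}
    \sum_{0\leq j<N}v_i(T^jx)\geq N\int g_i-M,
    \qquad
    \sum_{|j|<N}u(T^jx)\leq 2N\int f+M.
  \end{equation*}
  By \eqref{integrals}, we can fix $N$ such that
  \begin{equation}
    \label{surplus}
    \sum_{0\leq j<N}v_i(T^jx)>\sum_{|j|<N}u(T^jx)
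    \qquad\text{for all }x\in U_i.
  \end{equation}

  \smallskip\noindent\emph{Greedy matching.}
  Consider the maps $\gamma\colon x\mapsto T^jx+z$ with $0\leq j<N$ and
  $z\in\ZZ^n$. Only finitely many of them satisfy
  $\gamma(U_i)\cap V_i\neq\emptyset$. Go through these one after the
  other. At the step $\gamma$, match each unmatched point $x\in U_i$
  with $\gamma(x)$, provided that $\gamma(x)$ lies in $V_i$ and has not
  been used at an earlier step. The sets involved remain polyhedral.
  The result is a piecewise unimodular injection from a subset of $U_i$
  to $V_i$.

  Suppose that some $x\in U_i$ is left unmatched. The left-hand side of
  \eqref{surplus} counts the pairs $(j,y)$ with $0\leq j<N$ and
  $y\in V_i\cap(T^jx+\ZZ^n)$. Each such $y$ has been used, for otherwise
  $x$ would have been matched with it. Let $x'\in U_i$ be its partner,
  and let $j'$ be the exponent of $T$ at the step where they were
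  matched. Then $x'\in T^{j-j'}x+\ZZ^n$ and $|j-j'|<N$. So $(j-j',x')$
  is one of the pairs counted by the right-hand side of \eqref{surplus}.

  The point $x'$ determines $y$ and $j'$. The map
  $(j,y)\mapsto(j-j',x')$ is therefore injective, which contradicts
  \eqref{surplus}. Hence $U_i\preceq V_i$, and the first statement is
  proved.

  \smallskip
  Assume finally that $N_d(U)\leq N_d(V)$ for all $d$. The number of
  unused points of denominator $d$ in $V$ is
  $N_d(V)-N_d(U\setminus E)$, which is at least $N_d(U\cap E)$. By lemma
  \ref{transitive}, the injection extends to the finite set $U\cap E$.
\end{proof}

\subsection{The cancellation theorem}

\begin{lemma}
  \label{points}
  Let $E$ be a finite set of rational points. If
  $A\sqcup E\sim B\sqcup E$, then $A\sim B$.
\end{lemma}

\begin{proof}
  We may assume that $E$ is a single point $e$, lying outside $A$ and
  $B$. Let $f$ be the given bijection. If $f(e)=e$, restrict $f$ to
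  $A$. Otherwise, modify $f$ by sending $f^{-1}(e)$ directly to $f(e)$.
  These two points are in the same orbit under $\Gamma$.
\end{proof}

\begin{theorem}
  \label{cancellation}
  Let $A$ and $B$ be rich polyhedral sets. If $[A]=[B]$, then $A\sim B$.
\end{theorem}

\begin{proof}
  Let $X$ be as in \eqref{stable}. Cut $X$ into finitely many pieces of
  small volume and cancel them one at a time. Adding pieces to $A$ and
  $B$ keeps them rich and does not decrease their volume. So we may
  assume that
  \begin{equation*}
    (2n+1)\vol X<\vol A.
  \end{equation*}
  We may also assume that $X$ is disjoint from $A$ and $B$. Let
  $f\colon A\cup X\to B\cup X$ be a piecewise unimodular bijection, and
  put
  \begin{equation*}
    D=A\cap f^{-1}(B).
  \end{equation*}
  Then $\vol D\geq\vol A-\vol X>2n\vol X$.

  We first modify $f$ so that $D$ becomes rich. By lemma \ref{rich}(a),
  there are only finitely many $d$ such that $D$ is solid at no point
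  of denominator $d$. Consider one of them. The sets $A$ and
  $f^{-1}(B)$ are rich. Hence $A\setminus D$ is solid at a point $y$ of
  denominator $d$, and the set
  \begin{equation*}
    f^{-1}(B)\setminus D=X\cap f^{-1}(B)
  \end{equation*}
  is also solid at a point of denominator $d$. By lemma \ref{germs},
  there is a polyhedral subset $G$ of $A\setminus D$, solid at $y$,
  with a piecewise unimodular injection $\phi\colon G\to X\cap f^{-1}(B)$.

  Precompose $f$ with the involution that exchanges each $x\in G$ with
  $\phi(x)$ and fixes all other points. This replaces $D$ by $D\cup G$,
  which is solid at $y$. After finitely many such steps, $D$ is rich.

  By proposition \ref{packing}, there is now a finite set $E\subset X$
  of rational points such that $X'=X\setminus E$ satisfies
  $X'\preceq D$. Write $D\sim D'\sqcup X'$, and put
  \begin{equation*}
    A'=A\setminus D,\qquad B'=B\setminus f(D).
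  \end{equation*}
  The restriction of $f$ shows that $A'\sqcup X\sim B'\sqcup X$. By
  lemma \ref{points}, $A'\sqcup X'\sim B'\sqcup X'$. Therefore
  \begin{equation*}
    A\;\sim\;D'\sqcup X'\sqcup A'\;\sim\;D'\sqcup X'\sqcup B'
    \;\sim\;D\sqcup B'\;\sim\;B.
  \end{equation*}
\end{proof}

\begin{remark}
  The theorem is not restricted to lattice polytopes. It applies to all
  $n$-dimensional rational polytopes that contain at least two lattice
  points, as these are rich. Two such polytopes are equidecomposable as
  soon as they are not separated by any additive $\Gamma$-invariant
  function on polyhedral sets, with values in an abelian group.
\end{remark}

\section{Lattice polytopes}
\label{lattice}

We now prove the main result and draw some consequences. The dimension
$n\geq1$ is arbitrary.

\begin{theorem}
  \label{main}
  Let $A$ and $B$ be lattice polytopes in $\RR^n$, or more generally
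  lattice sets.
  \begin{enumerate}
  \item[(a)] $A\sim B$ if and only if $A$ and $B$ have the same Ehrhart
    polynomial.
  \item[(b)] $A\preceq B$ if and only if $N_d(A)\leq N_d(B)$ for every
    $d\geq1$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Both conditions are necessary, as seen in section \ref{cutting}.
  Statement (b) implies (a). Indeed, if $L_A=L_B$, then all the numbers
  $N_d$ agree. The complement of the image of $A$ in $B$ is then a
  polyhedral set without rational points, so it is empty.

  Assume that $N_d(A)\leq N_d(B)$ for all $d$. By \eqref{LN}, we have
  $L_A\leq L_B$, and so $\dim A\leq\dim B$.

  If $\dim B\leq1$, both sets are disjoint unions of lattice points and
  unimodular open segments. These are counted by $N_1$ and $N_2$
  respectively, and the result is clear.

  Let $\dim B\geq2$. Every lattice cell of dimension at most $k$ can be
  moved into $\RR^k\times\{0\}$ by an element of $\Gamma$, and
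  unimodular maps of $\RR^k$ extend to $\RR^n$. We may thus assume that
  $n=\dim B$. By lemma \ref{rich}(c), $B$ is rich.

  If $\dim A<n$, then $\vol A=0$, and proposition \ref{packing} gives
  $A\preceq B$.

  If $\dim A=n$, then $A$ is rich too. By proposition \ref{bk}, we can
  write
  \begin{equation*}
    [B]-[A]=\sum_jc_j[\Delta_j]=[V]-[U].
  \end{equation*}
  Here $V$ consists of $c_j$ copies of $\Delta_j$ for each positive
  $c_j$, and $U$ consists of $-c_j$ copies of $\Delta_j$ for each
  negative $c_j$. We have $N_d(U)\leq N_d(V)$ for all $d$.

  We claim that $U\preceq V$. This is trivial if all the $c_j$ vanish.
  Otherwise, let $k$ be the largest index with $c_k\neq0$. Since
  $L_B-L_A\geq0$, we have $c_k>0$. If $k\leq1$, then $U$ is empty,
  because $c_0=N_1(B)-N_1(A)\geq0$. If $k\geq2$, place $U$ and $V$ in
  $\RR^k$. There $V$ is rich and $U$ has volume zero, so proposition
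  \ref{packing} proves the claim.

  Write $V\sim U\sqcup R$. Then $[A\sqcup R]=[B]$, and both sets are
  rich. Theorem \ref{cancellation} gives $A\sqcup R\sim B$, and hence
  $A\preceq B$.
\end{proof}

\begin{remark}
  The pieces are rational simplices. The proof gives no useful bound on
  their number or on the denominators of their vertices.
\end{remark}

\subsection{The $h^*$-vector}

Let $P$ be a lattice polytope of dimension $n$. Its $h^*$-vector is
defined by
\begin{equation}
  L_P(m)=\sum_{i=0}^nh_i^*\binom{m+n-i}{n}.
\end{equation}
The $h_i^*$ are nonnegative integers, by a theorem of Stanley
\cite{stanley_decomp}.

Let $H_i$ be a closed unimodular $n$-simplex from which $i$ facets have
been removed. It is a lattice set, with Ehrhart polynomial
$\binom{m+n-i}{n}$. Theorem \ref{main}(a) therefore gives the following
normal form.

\begin{corollary}
  Every lattice polytope $P$ of dimension $n$ is equidecomposable with
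  the disjoint union, over $0\leq i\leq n$, of $h_i^*$ copies of $H_i$.

  In particular, if $Q$ is another lattice polytope of dimension $n$
  and $h_i^*(P)\leq h_i^*(Q)$ for all $i$, then $P\preceq Q$.
\end{corollary}

\subsection{Transport of $q$-analogues}

Let $P$ and $Q$ be lattice polytopes in $\RR^n$ with $L_P=L_Q$, and let
$f\colon Q\to P$ be a piecewise unimodular bijection. For every
$m\geq1$, the map $x\mapsto mf(x/m)$ is a bijection between the lattice
points of $mQ$ and those of $mP$. For every integer linear form
$\lambda$, we get
\begin{equation}
  \sum_{x\in mP\cap\ZZ^n}q^{\lambda(x)}
  =\sum_{x\in mQ\cap\ZZ^n}q^{m\lambda(f(x/m))}.
\end{equation}
So every $q$-Ehrhart polynomial of $P$, in the sense of
\cite{chapoton}, also enumerates the lattice points in the dilates of
$Q$. The statistic is piecewise linear in $(m,x)$, though not
necessarily continuous.

\section{$q$-Ehrhart series}
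\label{weighted}

In this section, the maps are required to preserve a linear form. The
positivity and genericity conditions of \cite{chapoton} will not be
needed.

\medskip

A \textbf{weighted cell} is a cell $S$ in some $\RR^n$, together with
an integer linear form $\lambda$ on $\RR^n$. Its $q$-Ehrhart series is
\begin{equation}
  \ehr_{S,\lambda}(t,q)=\sum_{m\geq1}t^m\sum_{x\in mS\cap\ZZ^n}q^{\lambda(x)}.
\end{equation}
A \textbf{weighted set} is a finite formal disjoint union of weighted
cells, which may live in different spaces. Its series is the sum of the
series of its cells. For a lattice polytope with a linear form, this is
the series of \cite{chapoton} without its constant term $1$.

Two weighted cells are congruent if there is an affine bijection
between them that matches rational points with rational points of the
same denominator, and preserves the values of the linear forms. This
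notion does not refer to the ambient spaces. We write $A\approx B$ if
the weighted sets $A$ and $B$ can be subdivided into cells that are
congruent in pairs. In that case they have the same $q$-Ehrhart series.

\subsection{Half-open simplices}

Fix a finite list of pairs of integers $(d_i,e_i)$, indexed by a set
$R$, with all $d_i\geq1$. Consider the simplex
\begin{equation}
  \Sigma=\Bigl\{y\in\RR_{\geq0}^R:\sum_id_iy_i=1\Bigr\},
\end{equation}
with the linear form $\sum e_iy_i$. For $T\subset R$, put
\begin{equation*}
  \Sigma_T=\{y\in\Sigma:y_i>0\text{ for all }i\in T\},
  \qquad
  \mu_T=\prod_{i\in T}t^{d_i}q^{e_i}.
\end{equation*}
When $T$ is nonempty, the $q$-Ehrhart series of $\Sigma_T$ is
\begin{equation}
  \label{halfopen}
  \frac{\mu_T}{\prod_{i\in R}(1-t^{d_i}q^{e_i})}.
\end{equation}
When $T$ is empty, it is this expression minus $1$.

\begin{lemma}
  \label{reflection}
  If $\mu_T=\mu_{T'}$, there is a bijection from $\Sigma_T$ to
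  $\Sigma_{T'}$ given piecewise by elements of $\GL(\ZZ^R)$ that
  preserve both forms $\sum d_iy_i$ and $\sum e_iy_i$.
\end{lemma}

\begin{proof}
  Assume that $T\neq T'$. Put $I=T\setminus T'$ and $J=T'\setminus T$.
  Then $\mu_I=\mu_J$, so both sets are nonempty. Both linear forms
  vanish on the vector $w=\one_J-\one_I$, where $\one_I$ and $\one_J$
  are the indicator vectors.

  Use the identity on $\Sigma_T\cap\Sigma_{T'}$. A point $y$ of
  $\Sigma_T\setminus\Sigma_{T'}$ satisfies
  \begin{equation*}
    s=\min_{i\in I}y_i>0\qquad\text{and}\qquad\min_{j\in J}y_j=0.
  \end{equation*}
  Send it to $y+sw$. The two minima are exchanged, so the image lies in
  $\Sigma_{T'}\setminus\Sigma_T$. The inverse map is obtained by
  exchanging $I$ and $J$.

  Order $R$, and cut the domain according to the first indices $i\in I$
  and $j\in J$ at which the minima are attained. On each part, the map
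  agrees with $y\mapsto y+(y_i-y_j)w$. This is an integer linear
  involution, because $w_i-w_j=-2$.
\end{proof}

\subsection{The universal property}

\begin{theorem}
  \label{universal}
  Two weighted sets $A$ and $B$ have the same $q$-Ehrhart series if and
  only if $A\sqcup X\approx B\sqcup X$ for some weighted set $X$.

  Hence every function on weighted sets that is additive, invariant
  under $\approx$ and valued in an abelian group is determined by the
  $q$-Ehrhart series.
\end{theorem}

\begin{proof}
  The condition is sufficient, since the series is additive. For the
  converse, we must show that $A$ and $B$ have the same class in the
  Grothendieck group of weighted sets up to $\approx$.

  Every rational cone has a subdivision into cones that are generated
  by part of a lattice basis \cite[\S2.6]{fulton}. Apply this to the
  cone over $\{1\}\times S$, for each cell $S$ of $A$ and $B$. We may
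  then assume that, for each cell, the primitive generators $(d,v)$ of
  its cone are part of a lattice basis.

  Attach the pair $(d,\lambda(v))$ to each generator. Let
  $(d_i,e_i)_{i\in R}$ be the list of all these pairs, over all cells
  of $A$ and $B$. Sending generators to basis vectors shows that each
  cell is congruent to an open face
  \begin{equation*}
    F_Y=\{y\in\Sigma:y_i>0\text{ if and only if }i\in Y\}
  \end{equation*}
  of $\Sigma$, for some nonempty $Y\subset R$. By inclusion-exclusion,
  \begin{equation*}
    [F_Y]=\sum_{T\supset Y}(-1)^{\#(T\setminus Y)}[\Sigma_T].
  \end{equation*}
  It follows that $[A]-[B]=\sum c_T[\Sigma_T]$, where the $c_T$ are
  integers and $T$ runs over the nonempty subsets of $R$.

  The two series are equal, so \eqref{halfopen} gives
  $\sum c_T\mu_T=0$. In other words, for each monomial $\mu$, the $c_T$
  with $\mu_T=\mu$ add up to zero. By lemma \ref{reflection}, the
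  corresponding classes $[\Sigma_T]$ are all equal. Therefore $[A]=[B]$.
\end{proof}

The next example shows that theorem \ref{main}(a) does not carry over
word for word to the weighted setting.

\begin{example}
  For $p=1,2$, let $Q_p$ be the parallelogram with vertices $(0,0)$,
  $(1,0)$, $(p,5)$, $(p+1,5)$, and let $\lambda(x,y)=y$. At an integer
  height $y$ between $0$ and $5m$, the dilate $mQ_p$ has $m+1$ lattice
  points if $5$ divides $y$, and $m$ lattice points otherwise. So $Q_1$
  and $Q_2$ have the same $q$-Ehrhart series.

  The elements of $\Gamma$ that preserve $\lambda$ act on the line
  $y=1$ by maps $x\mapsto\pm x+z$ with $z\in\ZZ$. The slices of $Q_1$
  and $Q_2$ on this line are the two segments of example
  \ref{segments}. Hence no bijection from $Q_1$ to $Q_2$ is given
  piecewise by such elements.
\end{example}

\section{Posets and $P$-partitions}
\label{posets}

For order polytopes, no pieces need to be added, and the maps can be
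taken in $\Gamma$. This section proves the exact $q$-analogue of
theorem \ref{main}(a) in this case.

\medskip

Let $P$ be a poset with $n$ elements. Its order polytope $Q_P$
\cite{stanley_2p} is the set of order-preserving maps $z$ from $P$ to
$[0,1]$. Let $\lambda$ be the sum of the coordinates. By
\cite{chapoton}, the pair $(Q_P,\lambda)$ has a $q$-Ehrhart polynomial
of degree $n$. Its values at the $q$-integers are the coefficients of
the $q$-Ehrhart series.

\begin{theorem}
  \label{order}
  Two finite posets $P$ and $P'$ have the same $q$-Ehrhart polynomial
  if and only if they have the same cardinality and there is a
  bijection from $Q_P$ to $Q_{P'}$ given piecewise by elements of
  $\Gamma$ that preserve the sum of the coordinates.
\end{theorem}

\begin{proof}
  Such a bijection preserves the $q$-Ehrhart series. Conversely, assume
  that the polynomials are equal. Their common degree $n$ is the
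  cardinality of both posets.

  Label $P$ by $1,\dots,n$ along a linear extension. We use the basic
  decomposition in the theory of $P$-partitions \cite{stanley_ordered}.
  Sorting the coordinates of a point, with ties broken by the labels,
  partitions $Q_P$ into the sets
  \begin{equation*}
    0\leq z_{w_1}\leq\dots\leq z_{w_n}\leq1,\qquad
    z_{w_j}<z_{w_{j+1}}\text{ whenever }w_j>w_{j+1},
  \end{equation*}
  where $w$ runs over the linear extensions of $P$.

  Put $z_{w_0}=0$ and $z_{w_{n+1}}=1$, and let
  $y_{n-j}=z_{w_{j+1}}-z_{w_j}$ for $0\leq j\leq n$. This is an affine
  unimodular identification of $\RR^n$ with the hyperplane
  $\sum y_i=1$, under which $\lambda=\sum iy_i$. Take
  $R=\{0,\dots,n\}$ and $(d_i,e_i)=(1,i)$. The set attached to $w$ then
  becomes $\Sigma_{T(w)}$, where $T(w)=\{n-j:w_j>w_{j+1}\}$. Exactly one
  $w$ has $T(w)$ empty. By \eqref{halfopen},
  \begin{equation*}
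    1+\ehr_{Q_P,\lambda}(t,q)
    =\frac{\sum_w\mu_{T(w)}}{(1-t)(1-qt)\cdots(1-q^nt)}.
  \end{equation*}

  The same holds for $P'$. The linear extensions of $P$ and $P'$ can
  therefore be matched so that the monomials $\mu_{T(w)}$ agree. Apply
  lemma \ref{reflection} to each matched pair. The linear maps that it
  provides preserve $\sum y_i$ and $\sum iy_i$, so they induce elements
  of $\Gamma$ that preserve $\lambda$.
\end{proof}

\begin{example}
  Let $P$ be the disjoint union of a point and the product of two
  chains with two elements. Let $P'$ be the disjoint union of two chains
  with two and three elements. By MacMahon's formula, both
  $q$-Ehrhart polynomials take the value
  \begin{equation*}
    \frac{[m+1]_q^2\,[m+2]_q^2\,[m+3]_q}{[2]_q^2\,[3]_q}
  \end{equation*}
  at the $q$-integer $[m]_q=(q^m-1)/(q-1)$. The two order polytopes have
  $8$ and $7$ facets, so they are not affinely equivalent. By theorem
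  \ref{order}, each can be cut and rearranged into the other without
  changing the sum of the coordinates of any point.
\end{example}

\end{document}
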